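\documentclass{article}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof} }{\hfill $\Box$ \end{trivlist}}
\newenvironment{definition}{\begin{trivlist}\item[]{\bf Definition}\em }{\end{trivlist}}
\newenvironment{remark}{\begin{trivlist}\item[]{\bf Remark} }{\end{trivlist}}
\newenvironment{example}{\begin{trivlist}\item[]{\bf Example} }{\end{trivlist}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\rH}{\overline{H}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{Homology fibre bundles over aspherical projective manifolds}
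\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a morphism from a projective manifold to an aspherical projective manifold is a rational homology fibre bundle whenever its pull-back to the universal cover has finite-dimensional rational homology. This settles the rational homology version of a question of Fern\'andez de Bobadilla and Koll\'ar for every base. The main step is a non-vanishing theorem for perverse sheaves of geometric origin. We deduce a smoothness criterion and a non-finiteness result for normal subgroups of K\"ahler groups.
\end{abstract}

\section{Introduction}

In~\cite{kp12} Koll\'ar and Pardon studied projective varieties with semialgebraic universal cover. Their work led to the following question, which was taken up by Fern\'andez de Bobadilla and Koll\'ar~\cite{bk12}. Let $f:X\rightarrow Y$ be a morphism of smooth projective varieties (our varieties are complex, and irreducible unless we say otherwise). Assume that $Y$ is aspherical, meaning that its universal cover $\tY$ is contractible, and put
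$$\tX=X\times_Y\tY.$$
If $\tX$ has the homotopy type of a finite CW complex, must $f$ be a fibre bundle?

The conclusion can be understood in a differentiable, homotopical, or homological sense. One calls $f$ a rational homology fibre bundle if the sheaves $R^if_*\Q$ are all locally constant, and an integral homology fibre bundle if the same holds for the $R^if_*\Z$. Liu, Maxim, and Wang~\cite{lmw21} proved the integral version when $Y$ is an abelian variety, and the rational version when $Y$ is a compact ball quotient. We prove the rational version in general, with no hypothesis on the fundamental group or the curvature of $Y$.

\begin{thm}
\label{main}
Let $f:X\rightarrow Y$ be a morphism of smooth projective varieties, with $Y$ aspherical. The following are equivalent.
\begin{enumerate}[(a)]
\item The homology $H_*(\tX,\Q)$ is finite-dimensional.
\item The morphism $f$ is a rational homology fibre bundle.
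\item The inclusion of every fibre in $\tX$ is an isomorphism on rational homology.
\end{enumerate}
If $X$ is allowed to have arbitrary singularities, then the intersection cohomology $IH^*(\tX,\Q)$ is finite-dimensional if and only if the cohomology sheaves of $Rf_*IC_X$ are locally constant.
\end{thm}

We do not settle the integral, homotopical, or differentiable versions of the question.

Theorem~\ref{main} follows from a statement about individual sheaves. We say that a simple perverse sheaf on $Y$ has {\em geometric origin\/} if one of its shifts is a direct summand of $Rf_*\Q_X$, for some morphism $f:X\rightarrow Y$ with $X$ smooth and projective.

\begin{thm}
\label{sheaf}
Let $Y$ be an aspherical smooth projective variety, and let $P$ be a simple perverse sheaf of geometric origin on $Y$.
\begin{enumerate}[(a)]
\item There is a unitary representation $\HH$ of $\pi_1(Y)$, possibly of infinite dimension, such that $H^*(Y,P\otimes\HH)\neq 0$.
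\item The cohomology $H^*(\tY,P)$ is infinite-dimensional, unless $P$ is a shifted local system on $Y$.
\end{enumerate}
\end{thm}

The proof has three ingredients.
\begin{enumerate}
\item A duality argument shows that a counterexample to (b) has no cohomology at all on $\tY$. This reduces (b) to (a).
\item A complex of vector bundles with non-zero Hilbert polynomial carries a non-zero harmonic form with values in some unitary representation. This comes from Gromov's method of twisting by a line bundle of small curvature~\cite{gromov91}.
\item The projector onto $P$ is a Hodge correspondence. We show that one of its twisted holomorphic Lefschetz numbers is non-zero, and this produces a complex to which the second step applies.
\end{enumerate}
The K\"ahler identities on $X$ then convert the harmonic form into a topological cohomology class on which the projector acts non-trivially.

As applications, we show that a fibre with isolated singularities cannot occur when $\tX$ has finite-dimensional homology, and that any jump in the Betti numbers of the fibres of a map between aspherical projective manifolds forces the kernel on fundamental groups to have infinite-dimensional homology. The last section relates our argument to earlier ones.

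\section{Mellin transforms}

From now on $Y$ is an aspherical smooth projective variety of dimension $n$, with fundamental group $\Gamma$, and $L$ is a very ample line bundle on $Y$. We use the same symbol for a $\Gamma$-module and the associated local system, and we usually omit pull-backs from $Y$ from the notation. Constructible sheaves have rational coefficients.

Let $P$ be a bounded constructible complex on $Y$. For a suitable finite triangulation, $P$ is represented by a bounded complex of sheaves that are constant along the open simplices and have finite-dimensional stalks; see Chapter~VIII of~\cite{ks90}. Its cohomology is then computed by cellular cochains. Put
$$C(P)=\bigoplus_{\sigma}P_{\sigma}^{\vee},$$
where $\sigma$ runs over the simplices of $\tY$, with the transpose of the cellular differential. This is a bounded chain complex of finitely generated free $\Q\Gamma$-modules. Up to duality, it is the non-abelian Mellin transform of~\cite{lmw21}. For every $\Gamma$-module $V$, of any dimension, we have
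\begin{equation}
\label{cellular}
H^k(\tY,P)=H_k(C(P))^{\vee},\qquad H^k(Y,P\otimes V)=H^k\big(\Hom_{\Gamma}(C(P),V)\big).
\end{equation}

\begin{lemma}
\label{dichotomy}
Let $P$ be a simple perverse sheaf on $Y$ such that $H^*(\tY,P)$ is finite-dimensional. Then either $P$ is a shifted local system, or $H^*(Y,P\otimes V)=0$ for every $\Gamma$-module $V$.
\end{lemma}

\begin{proof}
Write $M_k=H_k(C(P))$. These modules are finite-dimensional by~(\ref{cellular}). Since $Y$ is aspherical, there is a spectral sequence
$$E_2^{i,k}=\mathrm{Ext}^i_{\Gamma}(M_k,V)=H^i(Y,M_k^{\vee}\otimes V)\Longrightarrow H^{i+k}(Y,P\otimes V),$$
concentrated in $0\leq i\leq 2n$. If all the $M_k$ vanish, the second alternative holds. Otherwise let $a$ and $b$ be the least and greatest $k$ with $M_k\neq 0$. The two corners of the spectral sequence give
$$H^a(Y,P\otimes M_a)=\End_{\Gamma}(M_a)\neq 0$$
and
$$H^{b+2n}(Y,P\otimes M_b)=H^{2n}(Y,\End M_b)\neq 0.$$
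The last group is non-zero because Poincar\'e duality identifies it with the coinvariants of $\End M_b$, on which the trace is non-zero.

A perverse sheaf on $Y$ has cohomology only in degrees $-n,\ldots,n$; see Section~4.2.4 of~\cite{bbd82}. Hence $a\geq -n$ and $b+2n\leq n$, which forces $a=b=-n$. Therefore $M=H^{-n}(\tY,P)$ is a non-zero finite-dimensional $\Gamma$-module. It is the space of sections over $\tY$ of the lowest cohomology sheaf of $P$, so evaluation defines a non-zero morphism $M[n]\rightarrow P$. As $P$ is simple, it is a quotient of $M[n]$ in the category of perverse sheaves. Thus $P$ is a shifted local system.
\end{proof}

\section{Unitary coefficients}

Let $\HH$ be a unitary representation of $\Gamma$ on a Hilbert space. It defines a flat Hermitian bundle on $Y$, and on any smooth projective variety $X$ mapping to $Y$. The Poincar\'e lemma holds for smooth $\HH$-valued forms, so these forms compute $H^*(X,\HH)$.

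Let $E$ be a bounded complex of holomorphic vector bundles on $X$. Denote by $A^{\bullet}(E\otimes\HH)$ the total complex of smooth $(0,*)$-forms with values in $E\otimes\HH$. Its differential $\delta$ is the sum of $\bar{\partial}$ and the differential of $E$.

\begin{definition}
The reduced cohomology $\rH^*(X,E\otimes\HH)$ is the kernel of $\delta$ modulo the $C^{\infty}$-closure of its image.
\end{definition}

Every object of the bounded derived category $D^b(X)$ of coherent sheaves is represented by such a complex. Morphisms $E\rightarrow E'$ in $D^b(X)$ are the degree zero Dolbeault classes with values in $E^{\vee}\otimes E'$, and composition is given by the wedge product. Consequently, reduced cohomology is a linear functor on $D^b(X)$.

Choose a K\"ahler metric on $X$ and Hermitian metrics on the terms of $E$. Put $\Delta=\delta\delta^*+\delta^*\delta$, and let $\Pi$ be the orthogonal projection onto the kernel of $\Delta$.

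\begin{lemma}
\label{hodge}
Let $u\in A^{\bullet}(E\otimes\HH)$ be closed.
\begin{enumerate}[(a)]
\item The form $\Pi u$ is smooth, and $u-\Pi u$ is a $C^{\infty}$-limit of exact forms. Thus reduced cohomology is isomorphic to the space of harmonic forms.
\item If $u$ is non-zero in reduced cohomology, then there is a closed form $v$ with values in $E^{\vee}\otimes K_X\otimes\HH^{\vee}$ such that $\int_X\langle u\wedge v\rangle\neq 0$.
\item If $E=\Omega^p_X$, with the induced metric, then $\Pi u$ is $d$-closed.
\end{enumerate}
\end{lemma}

\begin{proof}
In a local flat trivialization of $\HH$, the operator $\Delta$ acts on each coordinate separately. Squaring the usual local elliptic and Sobolev estimates and summing over an orthonormal basis shows that they remain valid for $\HH$-valued forms. Hence $\Delta$ is essentially self-adjoint, and the seminorms $\|\Delta^ku\|_{L^2}$ define the $C^{\infty}$ topology. By the spectral theorem, $e^{-t\Delta}u$ converges to $\Pi u$ in this topology as $t\rightarrow\infty$. Since
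$$u-e^{-t\Delta}u=\delta\int_0^t\delta^*e^{-s\Delta}u\,ds,$$
and harmonic forms are orthogonal to exact ones, (a) follows.

For (b), define $v$ by $\int_X\langle w\wedge v\rangle=(w,\Pi u)_{L^2}$ for all $w$. It is closed because $\Pi u$ is orthogonal to exact forms, and it pairs with $u$ to give $\|\Pi u\|^2$. For (c), the K\"ahler identity $\Delta_d=2\Delta_{\bar{\partial}}$ is local, so it holds with flat unitary coefficients.
\end{proof}

We will use the twisted form of Atiyah's $L^2$-index theorem~\cite{atiyah76}, given in Section~2.3 of Gromov~\cite{gromov91}. Let $\mathcal{L}$ be a Hermitian line bundle with connection on $\tY$, whose first Chern form is the pull-back of a form $\eta$ on $Y$. Lift a Dirac-type operator from $Y$ and twist it by $\mathcal{L}$. Then the $L^2$-index of the resulting operator is the integral over $Y$ of the usual index form multiplied by $e^{\eta}$. In particular, the $L^2$-kernel is non-zero when this integral is non-zero.

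\begin{proposition}
\label{twist}
Let $E\in D^b(Y)$, and suppose that $\chi(Y,E\otimes L^k)\neq 0$ for some integer $k$. Then $\rH^*(Y,E\otimes\HH)\neq 0$ for some unitary representation $\HH$ of $\Gamma$.
\end{proposition}

\begin{proof}
Let $\omega$ be a K\"ahler form representing $c_1(L)$. Since $\tY$ is contractible, we can write $\omega=d\theta$ on $\tY$, with $\theta$ real. For $t\in\mathbb{R}$ let $\mathcal{L}_t$ be the trivial line bundle on $\tY$ with connection $d-2\pi it\theta$. Its first Chern form is $t\omega$. Let $D_t$ be the lift of $\delta+\delta^*$ twisted by $\mathcal{L}_t$, acting on sections of $S=\Lambda^{0,*}\otimes E$. The differential of $E$ contributes only a term of order zero. The $L^2$-index of $D_t$, from even to odd forms, is therefore
$$\int_Y\mathrm{ch}(E)e^{t\omega}\mathrm{td}(Y).$$
By Riemann-Roch this polynomial in $t$ is not identically zero. So $D_t$ has a non-zero $L^2$-kernel for all sufficiently small $t>0$.

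Let $R_t(x,y)$ be the Schwartz kernel of the projection onto this space. For $g\in\Gamma$ write $g^*\theta-\theta=d\phi_g$. The unitary operator $u\mapsto e^{-2\pi it\phi_g}g^*u$ commutes with $D_t$, and hence
\begin{equation}
\label{magnetic}
R_t(gx,gy)=e^{2\pi it(\phi_g(x)-\phi_g(y))}R_t(x,y).
\end{equation}
In particular $\tr R_t(x,x)$ descends to $Y$. Rescale $R_t$ so that this function has integral one over $Y$.

We can write $R_t(x,y)=\sum_ju_j(x)\otimes u_j(y)^*$ with $D_tu_j=0$. The integral of $\sum_j|u_j|^2$ over any compact subset of $\tY$ is bounded independently of $t$. The coefficients of $D_t$ converge smoothly on compact sets to those of $D_0$. Interior elliptic estimates therefore bound each $\sum_j|\nabla^lu_j|^2$ on compact sets, uniformly in $t$. By Cauchy-Schwarz, the same is true of all derivatives of $R_t$. Along a sequence $t\rightarrow 0$, the $R_t$ thus converge smoothly on compact sets to a positive semi-definite kernel $R$. It is annihilated by $D_0$ in the first variable, it is $\Gamma$-invariant by~(\ref{magnetic}), and
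$$\int_Y\tr R(x,x)=1.$$

The reproducing kernel construction gives a Hilbert space $\HH$ and a smooth section $u$ of $S\otimes\HH$ over $\tY$, whose values span a dense subspace of $\HH$, such that $R(x,y)=\langle u(x),u(y)\rangle_{\HH}$. The pair $(\HH,u)$ is unique up to a unique unitary isomorphism. The invariance of $R$ therefore gives a unitary action of $\Gamma$ on $\HH$ for which $u$ is equivariant. Since $\langle D_0u(x),u(y)\rangle_{\HH}=0$ for all $y$, we have $D_0u=0$. So $u$ descends to a non-zero harmonic form on $Y$, and Lemma~\ref{hodge} completes the proof.
\end{proof}

\section{Twisted Lefschetz numbers}

Let $f:X\rightarrow Y$ be a morphism with $X$ smooth and projective of dimension $m$, and put $\mathcal{K}=Rf_*\Q_X$. By Saito's decomposition theorem~\cite{saito88,saito90}, $\mathcal{K}$ splits in the derived category of mixed Hodge modules as a finite sum of shifts of simple polarizable Hodge modules. Fix one summand $N[-i]$, let $Z\subset Y$ be its support, and let $e\in\End(\mathcal{K})$ be the projector onto it.

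The perverse sheaf underlying $N$ is a sum of copies of a single simple perverse sheaf. Indeed, it is the intermediate extension of a semisimple local system carrying a simple variation of Hodge structure. By the theorem of the fixed part~\cite{schmid73}, the endomorphism algebra of this local system has a compatible Hodge structure. The Hodge circle group is connected, so it fixes the finitely many central idempotents. The isotypic components are therefore subvariations, and there can only be one.

The next lemma is a standard consequence of Saito's theory; compare de Cataldo and Migliorini~\cite{dm15}.

\begin{lemma}
\label{correspondence}
There are a smooth projective $W$, possibly disconnected, morphisms $p_1,p_2:W\rightarrow X$ with $fp_1=fp_2=h$, and a rational Hodge class $\gamma$ on $W$, with the following property. On a component of dimension $m+r$ the class $\gamma$ has type $(r,r)$, and $e$ is the sum over the components of the compositions
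$$\mathcal{K}\stackrel{p_1^*}{\longrightarrow}Rh_*\Q_W\stackrel{\gamma}{\longrightarrow}Rh_*\Q_W[2r]\stackrel{p_{2*}}{\longrightarrow}\mathcal{K}.$$
\end{lemma}

\begin{proof}
Put $T=X\times_YX$. Adjunction and base change give an isomorphism
$$\End(\mathcal{K})\cong H_{2m}(T,\Q)(-m).$$
For any smooth projective $W\rightarrow T$, it takes the displayed composition to the push-forward of $\gamma\cap[W]$; see Corti and Hanamura~\cite{ch00}. These operations lift to mixed Hodge modules, so $e$ is a Hodge class of weight zero. Take $W$ to be the disjoint union of resolutions of the components of $T$. By Proposition~8.2.5 of Deligne~\cite{deligne74}, the lowest weight part of $H_{2m}(T,\Q)(-m)$, which has weight zero, is the image of $H_{2m}(W,\Q)(-m)$. Polarizable Hodge structures are semisimple, so $e$ lifts to a Hodge class on $W$.
\end{proof}

Represent $\gamma$ by a closed form of pure type on each component. If $\alpha$ and $\beta$ are forms on $X$ with values in mutually dual bundles pulled back from $Y$, define
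$$Q(\alpha,\beta)=\int_Wp_1^*\alpha\wedge\gamma\wedge p_2^*\beta.$$
This makes sense because $fp_1=fp_2$.

We use $Q$ with two kinds of coefficients. First, $e$ acts on $H^*(X,\HH)=H^*(Y,\mathcal{K}\otimes\HH)$. For $d$-closed forms with values in $\HH$ and $\HH^{\vee}$, Lemma~\ref{correspondence} and the projection formula give
\begin{equation}
\label{action}
\int_Xe(\alpha)\wedge\beta=Q(\alpha,\beta).
\end{equation}
Second, for $\bar{\partial}$-closed forms with values in $L^k$ and $L^{-k}$, we take~(\ref{action}) as a definition. By Serre duality it defines an endomorphism $e$ of $H^q(X,\Omega_X^p\otimes L^k)$.

\begin{definition}
The twisted Lefschetz numbers of $e$ are
$$\tau^p(k)=\sum_q(-1)^q\tr\big(e\mid H^q(X,\Omega^p_X\otimes L^k)\big).$$
\end{definition}

\begin{proposition}
\label{lefschetz}
There are integers $p$ and $k$ such that $\tau^p(k)\neq 0$.
\end{proposition}

\begin{proof}
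Let $Y_j$ be the intersection of $j$ general members of $|L|$, and let $X_j$ and $W_j$ be its inverse images in $X$ and $W$. By Bertini's theorem they are smooth of codimension $j$, or empty. Define $\tau_j^p(k)$ as above, using $X_j$, $W_j$, and the restriction of $\gamma$. We claim that
\begin{equation}
\label{recursion}
\tau_j^p(k)-\tau_j^p(k-1)=\tau_{j+1}^p(k)+\tau_{j+1}^{p-1}(k-1).
\end{equation}

Write $S=X_j$ and $D=X_{j+1}$, so that $\mathcal{O}_S(D)\cong L$. Consider the restriction and residue sequences
$$0\rightarrow\Omega_S^p(\log D)(-D)\rightarrow\Omega_S^p\rightarrow\Omega_D^p\rightarrow 0,$$
$$0\rightarrow\Omega_S^p\rightarrow\Omega_S^p(\log D)\rightarrow\Omega_D^{p-1}\rightarrow 0,$$
tensored with powers of $L$. Serre duality interchanges their long exact sequences, replacing $p$ by $\dim S-p$. More precisely, let $\phi$ be a map in one long exact sequence and $\phi'$ the corresponding map in the other. Then
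$$\langle\phi u,v\rangle=c\langle u,\phi'v\rangle,$$
where the brackets denote integration over $S$ or $D$. By Stokes' theorem and the residue formula, the constant $c\neq 0$ depends only on which of the three maps $\phi$ is and on the parity of the total degree of $u$.

The same identities hold for the pair $(W_j,W_{j+1})$. The divisor $W_{j+1}$ is the pull-back of $D$ under both $p_1$ and $p_2$, so $p_1^*$ and $p_2^*$ commute with all the maps in these sequences. So does multiplication by $\gamma$, which has even degree. Hence $Q(\phi u,v)=cQ(u,\phi'v)$, with the same constant $c$. It follows that the endomorphisms defined on each term by $\langle eu,v\rangle=Q(u,v)$ commute with $\phi$.

Let $\ell^p(k)$ be the alternating trace on the cohomology of $\Omega_S^p(\log D)\otimes L^k$. Additivity of traces gives
$$\tau_j^p(k)=\ell^p(k-1)+\tau_{j+1}^p(k),\qquad\ell^p(k-1)=\tau_j^p(k-1)+\tau_{j+1}^{p-1}(k-1),$$
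and this proves~(\ref{recursion}).

Now suppose that all the $\tau^p(k)=\tau_0^p(k)$ vanish. Since $\tau_j^{-1}=0$, induction on $j$ and $p$ in~(\ref{recursion}) shows that all the $\tau_j^p(k)$ vanish. By the Hodge decomposition, $\sum_p(-1)^p\tau_j^p(0)$ is the Lefschetz number of the correspondence $(W_j,\gamma)$ acting on $H^*(X_j,\Q)$. The map $p_2$ is transverse to $X_j$, so its Gysin morphism commutes with restriction to $X_j$. The correspondence $(W_j,\gamma)$ therefore acts as the restriction of the projector $e$ to $Y_j$, and
$$\sum_p(-1)^p\tau_j^p(0)=(-1)^i\chi(Y_j,N|_{Y_j}).$$
Take $j=\dim Z$. Then $Y_j$ meets $Z$ in $\deg Z$ general points, near which $N$ is a shifted local system on $Z$ of some rank $\rho>0$. The right-hand side is $\pm\rho\deg Z$, a contradiction.
\end{proof}

\section{Non-vanishing}

In this section we prove Theorems~\ref{sheaf} and~\ref{main}. We keep the notation of Section~4, and fix $p$ as in Proposition~\ref{lefschetz}. The remaining step is to pass from coefficients in $L^k$ to unitary coefficients.

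\begin{proposition}
\label{key}
There is a unitary representation $\HH$ of $\Gamma$ such that $e$ acts non-trivially on $H^*(X,\HH)$.
\end{proposition}

\begin{proof}
Represent $Rf_*\Omega_X^p$ by a bounded complex $G$ of vector bundles on $Y$. By Grothendieck duality, $Rf_*\Omega_X^{m-p}$ is represented by
$$G'=G^{\vee}\otimes K_Y[n-m].$$
Choose Dolbeault representatives of the adjunction morphisms
$$\varepsilon:f^*G\rightarrow\Omega_X^p,\qquad\varepsilon':f^*G'\rightarrow\Omega_X^{m-p}.$$
The duality isomorphism is induced by the wedge product and the trace map. We can therefore normalize it so that, for all $c\in H^m(Y,G\otimes G')$,
\begin{equation}
\label{duality}
\int_Y\langle c\rangle=\int_X(\varepsilon\wedge\varepsilon')(f^*c),
\end{equation}
where $\langle c\rangle\in H^n(Y,K_Y)$ is obtained by contracting $G$ with $G^{\vee}$. By Serre duality, $\End(G)$ is dual to $H^m(Y,G\otimes G')$. So there is a unique $\hat{e}\in\End(G)$ such that, for all $c$,
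\begin{equation}
\label{ehat}
\int_Y\langle(\hat{e}\otimes 1)c\rangle=\int_W\gamma\wedge(p_1^*\varepsilon\wedge p_2^*\varepsilon')(h^*c).
\end{equation}

Let $\mathcal{E}$ be either $L^k$ or a unitary representation of $\Gamma$. Let $a$ and $b$ be closed forms on $Y$, of degrees $q$ and $m-q$, with values in $G\otimes\mathcal{E}$ and $G'\otimes\mathcal{E}^{\vee}$. Then
$$\alpha=\varepsilon(f^*a)\qquad\mbox{and}\qquad\beta=\varepsilon'(f^*b)$$
are $\bar{\partial}$-closed forms on $X$, of types $(p,q)$ and $(m-p,m-q)$. Contracting $\mathcal{E}$ with $\mathcal{E}^{\vee}$ in $a\wedge b$ gives an ordinary closed form $c$ with values in $G\otimes G'$, even when $\mathcal{E}$ has infinite rank. Substituting it in~(\ref{duality}) and~(\ref{ehat}) gives
\begin{equation}
\label{compare}
\int_Y\langle a\wedge b\rangle=\pm\int_X\alpha\wedge\beta,\qquad\int_Y\langle\hat{e}a\wedge b\rangle=\pm Q(\alpha,\beta).
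\end{equation}
The two signs agree, and depend only on $m$, $p$, and $q$.

First take $\mathcal{E}=L^k$. The maps $a\mapsto\alpha$ and $b\mapsto\beta$ are then the Leray isomorphisms on cohomology. By~(\ref{compare}), $\hat{e}$ induces the endomorphism $e$ of $H^q(X,\Omega_X^p\otimes L^k)$. The algebra $\End(G)$ is finite-dimensional and idempotents split in $D^b(Y)$. So we can write $G\cong\bigoplus_{\lambda}G_{\lambda}$, with $\hat{e}-\lambda$ nilpotent on $G_{\lambda}$, and then
$$\tau^p(k)=\sum_{\lambda}\lambda\,\chi(Y,G_{\lambda}\otimes L^k).$$
By Proposition~\ref{lefschetz}, there is some $\lambda\neq 0$ for which $G_{\lambda}$ has non-zero Hilbert polynomial. Proposition~\ref{twist} gives a unitary representation $\HH$ such that $\rH^*(Y,G_{\lambda}\otimes\HH)\neq 0$.

Now take $\mathcal{E}=\HH$. Since $\hat{e}$ is invertible on $G_{\lambda}$, there is a closed form $a$ such that $\hat{e}a$ is non-zero in reduced cohomology. By Lemma~\ref{hodge}(b) and~(\ref{compare}), we can choose $b$ so that $Q(\alpha,\beta)\neq 0$.

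The pairing $Q$ is continuous for the $C^{\infty}$ topology. By Stokes' theorem, it vanishes when one argument is $\bar{\partial}$-closed and the other is $\bar{\partial}$-exact. Lemma~\ref{hodge}(a), applied on $X$, therefore gives
$$Q(\Pi\alpha,\Pi\beta)=Q(\alpha,\beta)\neq 0.$$
The forms $\Pi\alpha$ and $\Pi\beta$ are $d$-closed by Lemma~\ref{hodge}(c). By~(\ref{action}), $e$ does not annihilate the class of $\Pi\alpha$ in $H^*(X,\HH)$.
\end{proof}

We can now prove Theorem~\ref{sheaf}.

\begin{proof}
Choose $f:X\rightarrow Y$ such that a shift of $P$ is a summand of $\mathcal{K}$, and choose the summand $N[-i]$ so that $P$ occurs in $N$. Then $N$ is a sum of copies of $P$. The image of $e$ on $H^*(X,\HH)$ is $H^{*-i}(Y,N\otimes\HH)$, so Proposition~\ref{key} gives (a). This excludes the second alternative in Lemma~\ref{dichotomy}, and (b) follows.
\end{proof}

Theorem~\ref{main} is a direct consequence.

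\begin{proof}
The complex $Rf_*\Q_X$ is a finite sum of shifts of simple perverse sheaves $P$ of geometric origin. By base change, $H^*(\tX,\Q)$ is the corresponding sum of the groups $H^*(\tY,P)$. If (a) holds, each of these is finite-dimensional. By Theorem~\ref{sheaf}, every $P$ is then a shifted local system, which gives (b). If (b) holds, the Leray spectral sequence over the contractible space $\tY$ gives (c). Clearly (c) implies (a).

If $X$ is singular, choose a projective resolution $\mu:X'\rightarrow X$. Then $IC_X$ is a summand of a shift of $R\mu_*\Q_{X'}$. So $Rf_*IC_X$ is again a finite sum of shifts of simple perverse sheaves of geometric origin, and the same argument applies.
\end{proof}

\begin{remark}
If $X$ is a rational homology manifold, for instance if it has quotient singularities, then $IC_X$ is a shift of $\Q_X$. Hence (a), (b), and (c) are equivalent for such $X$ too. Note also that the proof of Theorem~\ref{sheaf}(a) uses asphericity only to write $\omega=d\theta$. That statement therefore holds whenever $c_1(L)$ vanishes in $H^2(\tY,\mathbb{R})$.
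\end{remark}

\section{Applications}

Our first application answers the differentiable version of the question for morphisms with finitely many critical points in each fibre.

\begin{corollary}
\label{smooth}
Let $f:X\rightarrow Y$ be a morphism of smooth projective varieties, with $Y$ aspherical, and suppose that $H_*(\tX,\Q)$ is finite-dimensional. Then $f$ is surjective and flat, and every fibre that contains only finitely many critical points of $f$ is smooth. If this finiteness holds for all fibres, then $f$ is a differentiable fibre bundle.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, all fibres have the same rational Betti numbers, and they are non-empty. The top non-zero Betti number determines the dimension of a projective scheme. So all fibres have dimension $m-n$, and $f$ is flat because $X$ and $Y$ are smooth.

If a fibre $F$ contains finitely many critical points, these are isolated complete intersection singularities. Their Milnor numbers $\mu_x$ are positive, and a nearby smooth fibre $F'$ satisfies
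$$\chi(F')-\chi(F)=(-1)^{m-n}\sum_x\mu_x;$$
see Looijenga~\cite{looijenga84}. The left-hand side is zero, so there are no critical points on $F$. The last statement follows from Ehresmann's theorem.
\end{proof}

\begin{example}
Finiteness of rational homology does not imply smoothness in general. Let $C\rightarrow Y$ be a ramified double cover of a curve of positive genus. Let the covering involution act on an elliptic curve $E$ by translation by a point of order two, and put $X=(C\times E)/(\Z/2)$. The sheaves $R^if_*\Q$ are constant, so $\tX$ has the rational homology of $E$. However, $f$ has double fibres over the branch points.
\end{example}

The second application concerns finiteness properties of groups. For maps to curves, results of this kind are due to Dimca, Papadima, and Suciu~\cite{dps09}.

\begin{corollary}
Let $f:X\rightarrow Y$ be a morphism of aspherical smooth projective varieties that induces a surjection on fundamental groups, with kernel $\Lambda$. If two fibres of $f$ have different rational Betti numbers, then $H_k(\Lambda,\Q)$ is infinite-dimensional for some $k$. In particular, $\Lambda$ is not of type $FP_{\infty}$.
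\end{corollary}

\begin{proof}
The manifold $\tX$ is a classifying space for $\Lambda$. Its homology vanishes above degree $2m$, and has infinite total dimension by Theorem~\ref{main}.
\end{proof}

\section{Comparisons to other work}

The closest earlier work is that of Liu, Maxim, and Wang~\cite{lmw21}, from which we have taken the idea of studying the question through Mellin transforms of perverse sheaves. For abelian varieties they use the commutative Mellin transform, and for ball quotients they use positivity of Euler characteristics. Non-negativity of Euler characteristics of perverse sheaves has since been proved under linearity assumptions on the fundamental group, by Deng and Wang~\cite{dw24}. Euler characteristics alone cannot give Theorem~\ref{sheaf}, since they may vanish. For example, if $Y=Y'\times E$ with $E$ an elliptic curve, then every sheaf $P'\boxtimes\Q_E[1]$ has Euler characteristic zero. The twisted Lefschetz numbers of Section~4 detect all simple summands, including these.

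The twisting argument in Proposition~\ref{twist} is due to Gromov~\cite{gromov91}, who adapted an idea of Vafa and Witten. Eyssidieux~\cite{eyssidieux99,eyssidieux00} developed it for adjoint linear systems and coherent sheaves on infinite covers. Passing to a limiting Hilbert representation is also a familiar device; see Korevaar and Schoen~\cite{ks97}. What we add is the use of these methods on a single summand of a direct image. The correspondence of Lemma~\ref{correspondence} isolates this summand in both Dolbeault and topological cohomology, while all of the analysis takes place on the smooth compact manifolds $X$ and $Y$.

Our argument depends on the decomposition theorem and on Hodge theory, so it gives no information with coefficients in a finite field. This is why it does not reach the integral version of the question, which for abelian varieties is the stronger result of~\cite{lmw21}.

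\end{document}
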